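\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sob}{\mathbb D}
\newcommand{\Dom}{\mathsf D}
\newcommand{\Ran}{\mathsf R}
\newcommand{\Null}{\mathsf N}
\newcommand{\uL}{\underline L}
\newcommand{\ul}{\underline l}
\newcommand{\uLa}{\underline\Lambda}
\newcommand{\cO}{\mathscr O}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cR}{\mathscr R}
\newcommand{\cV}{\mathscr V}
\newcommand{\cD}{\mathscr D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\eps}{\varepsilon}

\begin{document}

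\title[Meyer inequalities on path space]
{Meyer inequalities on the path space of a compact Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be the Wiener measure on the paths of a compact Riemannian
manifold, let $D$ be the damped gradient, and let $L=D^*D$ be the associated
Ornstein--Uhlenbeck operator. We prove that for every $1<p<\infty$ the domain
of $\sqrt L$ in $L^p(\mu)$ is the Sobolev space $\Sob^{1,p}$, and that
$$\|\sqrt LF\|_p\eqsim\|DF\|_p .$$
No assumption is made on the sign or size of the curvature. Gradient bounds,
Littlewood--Paley--Stein inequalities and an $L^p$-Hodge decomposition follow.
The proof intertwines finite dimensional approximations of $L$ with
nonsymmetric operators on vector fields whose curvature part is triangular
with respect to the time parameter of the path.
\end{abstract}

\maketitle

\section{Introduction}

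Let $M$ be a compact Riemannian manifold and let $\mu$ be the law of Brownian
motion on $M$, run for unit time from a fixed point. The space of paths
carries a gradient $D$ and an Ornstein--Uhlenbeck operator $L=D^*D$. Our main
result (Theorem \ref{thm:main}) is the equivalence
\begin{equation}\label{eq:meyer}
\|\sqrt LF\|_p\eqsim\|DF\|_p,\qquad 1<p<\infty,
\end{equation}
together with the corresponding equality of domains.

On flat Wiener space these are the inequalities of Meyer \cite{Me}, on which
the Sobolev theory of the Malliavin calculus rests. A first order calculus on
curved path space has been available since the work of Bismut \cite{Bi},
Driver \cite{Dr}, Driver and R\"ockner \cite{DR}, and Fang and Malliavin
\cite{FM}, but to our knowledge \eqref{eq:meyer} has remained open there.
Cruzeiro and Zhang \cite{CZ} obtained $\|DF\|_p\lesssim\|(I+L)^\sigma F\|_p$
for $p<2$ and $\sigma>\frac12$. A recent theorem of Chen, Jiang, Li and Li
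\cite{CJLL} on local Dirichlet spaces reaches $\sigma=\frac12$ for $p\le2$.
Neither result uses any geometry. The range $p>2$ is different. The theorems
of Bakry \cite{Ba} and of Chen, Duong, Li and Yan \cite{CDLY} require a
pointwise bound of the type $|De^{-tL}F|^2\lesssim e^{-tL}|DF|^2$, and no such
bound is available on path space. The obstacle is that the bracket of two
tangent vector fields contains an infinitesimal rotation of the driving
Brownian motion, which has infinite Cameron--Martin norm; see Cruzeiro and
Malliavin \cite{CM}.

We start from an idea which Maas and van Neerven \cite{MN} used for
nonsymmetric operators on flat Wiener space. They showed that the Riesz
transform is governed by square function estimates for an operator $\uL$
satisfying $\uL D=DL$. This identity determines $\uL$ only on gradients. One
may therefore extend it to all vector fields in whichever way makes the
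estimates accessible, and the extension need not be symmetric. In \cite{MN}
the useful extension generates a tensor product semigroup. Here we write each
rotation as a divergence, and use the approximate symmetry of the Hessian to
arrange that the equation for the gradient at time $s$ is coupled only to
later times. The curvature part of the resulting operator is of second order,
like the Laplacian itself. However, it is of Volterra type, so an exponential
weight in time makes it as small as we please. A bilinear square function
estimate then follows by the Bellman function method of Nazarov and Treil
\cite{NT}, as applied to Riesz transforms by Carbonaro and Dragi\v cevi\'c
\cite{CD}.

All second order calculations are done on the spaces of piecewise geodesic
paths of Andersson and Driver \cite{AD}. Only first order information is
passed to the limit, so we do not need to know whether $L$ is essentially
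self-adjoint on cylindrical functions.

We work with the damped gradient of \cite{FM}, as in Elworthy and Li
\cite{EL}. The undamped gradient has an equivalent norm, so it may be used on
the right-hand side of \eqref{eq:meyer}. The generator of the undamped form
\cite{DR} equals our $L$ when $M$ is Ricci flat. For other $M$ we make no
claim about that generator.

\section{Statement of the main results}\label{sec:main}

We write $\Dom_p$, $\Ran_p$ and $\Null_p$ for the domain, range and kernel of
an operator in $L^p$. Functions are real valued, and $q$ denotes the exponent
conjugate to $p$.

\medskip\noindent
{\bf Assumption.} {\em $M$ is a compact connected Riemannian manifold of
dimension $d$ without boundary, and $\mu$ is the law on $C([0,1];M)$ of the
diffusion $x(t)$ with generator $\frac12\Delta$ started at a point $o$.}

\medskip
Let $O(M)$ be the orthonormal frame bundle, and fix a frame $u_0$ at $o$. Let
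$u(t)$ be the horizontal lift of $x(t)$ from $u_0$, and let $B(t)$ be its
anti-development, a Brownian motion in $\R^d$. The curvature and Ricci tensors
read in a frame $u$ are $\Rm_u$ and $\Ric_u$, with
$\Ric_u\xi=\sum_a\Rm_u(\xi,e_a)e_a$. For $s\le t$ define $T_{t,s}$ by
$$\partial_tT_{t,s}=-\tfrac12\Ric_{u(t)}T_{t,s},\qquad T_{s,s}=I.$$
Put $H:=L^2(0,1;\R^d)$. The gradient of a smooth cylindrical function
$F=\varphi(x(t_1),\dots,x(t_k))$ is the $H$-valued random variable
$$DF(s):=\sum_{i:\,t_i\ge s}T_{t_i,s}^*\,u(t_i)^{-1}\operatorname{grad}_i\varphi .$$
Thus $\ip{DF,h}$ is the derivative of $F$ along the field $u(t)\xi(t)$, where
\begin{equation}\label{eq:xi}
\xi'=h-\tfrac12\Ric_u\xi,\qquad \xi(0)=0.
\end{equation}
The integration by parts formula of \cite{Bi,Dr} reads
\begin{equation}\label{eq:ibp}
\E\ip{DF,h}=\E\Big[F\int_0^1\ip{h,dB}\Big],\qquad h\in H.
\end{equation}
Hence $D$ is closable in $L^p(\mu)$. The domain of its closure is denoted by
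$\Sob^{1,p}$. The self-adjoint operator $L:=D^*D$, with form domain
$\Sob^{1,2}$, gives a symmetric Markov semigroup $P(t)=e^{-tL}$.

\begin{theorem}[Domain of $\sqrt L$]\label{thm:main}
Let $1<p<\infty$. Then $\Dom_p(\sqrt L)=\Sob^{1,p}$, and
$$\|\sqrt LF\|_p\eqsim\|DF\|_p,\qquad F\in\Sob^{1,p},$$
with constants depending only on $p$ and $M$.
\end{theorem}

\begin{theorem}[Gradient bounds and square functions]\label{thm:LPS}
Let $1<p<\infty$. The family $\{\sqrt tDP(t):t>0\}$ is $R$-bounded from
$L^p(\mu)$ to $L^p(\mu;H)$, and
$$\Big\|\Big(\int_0^\infty|DP(t)F|^2\,dt\Big)^{1/2}\Big\|_p\eqsim\|F-\E F\|_p,
\qquad F\in L^p(\mu).$$
\end{theorem}

\begin{theorem}[Hodge decomposition and interpolation]\label{thm:hodge}
For $1<p<\infty$ the range of $D$ is closed and
$$L^p(\mu;H)=\Ran_p(D)\oplus\Null_p(D^*).$$
The spaces $\Sob^{1,p}$, $1<p<\infty$, form a complex interpolation scale.
\end{theorem}

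The last two theorems are deduced from the first in Section \ref{sec:cons}.
Sections \ref{sec:L}--\ref{sec:riesz} prove a uniform estimate in finite
dimensions, and Section \ref{sec:proof} passes to the limit.

\section{Consequences}\label{sec:cons}

By Theorem \ref{thm:main} the Riesz transform $\cR:=DL^{-1/2}(I-\E)$ is
bounded from $L^p(\mu)$ to $L^p(\mu;H)$. Here $L^{-1/2}(I-\E)$ is bounded on
$L^p(\mu)$, because $L$ has a spectral gap \cite{Fa} and so, by interpolation,
$P(t)(I-\E)$ decays exponentially.

\begin{proof}[Proof of Theorem \ref{thm:LPS}]
The operator $L$ has a bounded $H^\infty$-calculus of angle less than
$\frac\pi2$ on $L^p(\mu)$ \cite{Co}. Hence the operators $(tL)^{1/2}P(t)$ are
$R$-bounded and satisfy the upper square function estimate with respect to
$dt/t$; see \cite{KW}. Since $\sqrt tDP(t)=\cR(tL)^{1/2}P(t)$, and $\cR$ has a
bounded Hilbert space valued extension, we obtain the $R$-bound and the upper
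estimate. The lower estimate follows from the upper one in $L^q$ and the
identity
$$\E[(F-\E F)\Phi]=2\int_0^\infty\E\ip{DP(t)F,DP(t)\Phi}\,dt.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Both $\cR$ and $\cR^*$ are bounded for every exponent, and $\cR^*\cR=I-\E$.
So $\cR\cR^*$ is a bounded projection onto $\Ran_p(\cR)=\Ran_p(D)$. Its kernel
is the annihilator of $\Ran_q(D)$, which is $\Null_p(D^*)$. The last assertion
holds because $(I+L)^{1/2}$ maps each $\Sob^{1,p}$ isomorphically onto
$L^p(\mu)$.
\end{proof}

\section{The operator $L_n$}\label{sec:L}

Fix $n\ge1$ and put $\tau:=1/n$ and $N:=nd$. We give $\R^N$, with points
$b=(b_1,\dots,b_n)$, the standard Gaussian measure $\mu_n$. Until the end of
Section \ref{sec:riesz}, expectations and norms refer to $\mu_n$. Implied
constants never depend on $n$.

\subsection{Piecewise geodesic paths}
Put $v_j:=\sqrt\tau\,b_j$. Let $u_j$ be obtained from $u_{j-1}$ by parallel
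transport, for unit time, along the geodesic with initial velocity
$u_{j-1}v_j$. Let $x_j$ be the base point of $u_j$. Denote by $\theta_j$ and
$\omega_j$ the pull-backs under $u_j:\R^N\to O(M)$ of the canonical form and
the connection form. Their values lie in $\R^d$ and $\mathfrak{so}(d)$. The
forms
$$k_j:=db_j+\omega_{j-1}b_j,\qquad j=1,\dots,n,$$
make up a coframe, because $\omega_{j-1}$ involves only $db_1,\dots,db_{j-1}$.

Greek indices run over the pairs $\alpha=(i,a)$ with $1\le i\le n$ and
$1\le a\le d$, and we write $[\alpha]:=i$. Repeated Greek indices are summed,
except on the scalar weights $W_\alpha$ and $g_\alpha$ introduced below. The
frame dual to $k$ is
\begin{equation}\label{eq:frame}
X_\alpha=\partial_\alpha-\sum_{m>[\alpha]}
\ip{\omega_{m-1}(X_\alpha)b_m,\partial_{b_m}}.
\end{equation}
We declare it orthonormal and use it to identify vector fields with
$\R^N$-valued functions.

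Consider a variation of the $j$-th geodesic segment, with frames $\bar u(s)$,
$0\le s\le1$. By the structure equations, the canonical and connection
components $J$ and $\varpi$ of the variation satisfy $J'=dv_j+\varpi v_j$ and
$\varpi'=\Rm_{\bar u}(v_j,J)$. So $J$ is a Jacobi field with
$J(0)=\theta_{j-1}$ and $J'(0)=\sqrt\tau\,k_j$. For bounded $v_j$ this gives
\begin{align}
\theta_j&=A_j\theta_{j-1}+\sqrt\tau\,S_jk_j,\label{eq:theta}\\
\omega_j&=\omega_{j-1}+\Rm_{u_{j-1}}(v_j,\theta_{j-1})
+O\big(|v_j|^2|\theta_{j-1}|+\sqrt\tau\,|v_j||k_j|\big).\label{eq:omega}
\end{align}
Here $A_j=A(u_{j-1},v_j)$ and $S_j=S(u_{j-1},v_j)$, for smooth matrix
functions on $O(M)\times\R^d$ satisfying
\begin{equation}\label{eq:AS}
A(u,v)=I-\tfrac12\Rm_u(\,\cdot\,,v)v+O(|v|^3),\qquad S(u,v)=I+O(|v|^2).
\end{equation}
The quantities $\theta_m(X_\alpha)$ and $\omega_m(X_\alpha)$ depend only on
$b_1,\dots,b_m$, and they vanish for $m<[\alpha]$. For $\alpha=(i,a)$ and
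$m\ge i$,
\begin{equation}\label{eq:prod}
\theta_m(X_\alpha)=\sqrt\tau\,A_m\cdots A_{i+1}S_ie_a .
\end{equation}

\subsection{The connection}
Define a metric connection by
$$(\nabla_XV)_j:=XV_j+\omega_{j-1}(X)V_j,$$
and extend it to tensors. This is a discrete form of the Markovian connection
of \cite{CM}. We write $\nabla_\alpha s$ and $\nabla_\alpha\nabla_\beta s$ for
the components of $\nabla s$ and $\nabla^2s$. The curvature $R_{\alpha\beta}$
is the block diagonal skew matrix whose $m$-th block is
$$R_{\alpha\beta}(m)=\Rm_{u_{m-1}}\big(\theta_{m-1}(X_\alpha),
\theta_{m-1}(X_\beta)\big).$$
The definition of $k$ says that $\nabla_Xb=X$. The torsion is therefore
$R_{\alpha\beta}b$, and for every tensor $s$,
\begin{equation}\label{eq:ricci}
\nabla_\alpha\nabla_\beta s-\nabla_\beta\nabla_\alpha s
=R_{\alpha\beta}\cdot s-\nabla_{R_{\alpha\beta}b}\,s .
\end{equation}
The dot denotes the natural action of a skew matrix on tensors.

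Let $Q=(Q_{\alpha\beta})$ be a tensor whose values are block diagonal skew
matrices, with entries $Q_{\alpha\beta}^{\gamma\iota}$. We call it
\emph{adapted} if the block $Q_{\alpha\beta}(m)$ depends only on
$b_1,\dots,b_{m-1}$ and vanishes unless $m>[\alpha]$ and $m>[\beta]$. The
tensor $R$ is adapted. Every adapted tensor satisfies
\begin{equation}\label{eq:adapted}
Q_{\alpha\beta}^{\alpha\iota}=0,\qquad
\nabla_\gamma Q_{\alpha\beta}^{\gamma\iota}=0 .
\end{equation}
For the second identity, note that if $[\gamma]=m$, then $X_\gamma b_j=0$ and
$\omega_j(X_\gamma)=0$ for all $j<m$.

Put $D_nF:=(X_\alpha F)_\alpha$. Each rotation in \eqref{eq:frame} preserves
$\mu_n$, so the formal adjoint of $X_\alpha$ is $b_\alpha-X_\alpha$. Also
$\nabla_\alpha V_\alpha=X_\alpha V_\alpha$ for vector fields. Hence the formal
adjoint of $\nabla$, on tensors of any order, is
$$\delta Y=\nabla_\alpha^*Y_\alpha:=b_\alpha Y_\alpha-\nabla_\alpha Y_\alpha .$$
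Write $\|Y\|_{1,2}^2:=\|Y\|_2^2+\|\nabla Y\|_2^2$. The proper function $|b|$
has gradient of length one. So smooth compactly supported tensors are dense
among all locally Sobolev tensors for which this norm is finite. Let
$L_n=\delta D_n$ be the self-adjoint operator associated with the form
$\|D_nF\|_2^2$. It generates a symmetric Markov semigroup. Until Section
\ref{sec:proof} we write $D$ and $L$ for $D_n$ and $L_n$.

\subsection{Curvature bounds}
Set
$$\cO:=\{\tau|b|^2\le d+3\},\qquad
W_\alpha:=1+\tau^{-1/2}\max_m|\omega_m(X_\alpha)|,\qquad
W^2:=\tau\sum_\alpha W_\alpha^2 .$$

\begin{lemma}\label{lem:R}
On $\cO$ we have $|\theta_m(X_\alpha)|\lesssim\sqrt\tau$ and
\begin{equation}\label{eq:Rbound}
|R_{\alpha\beta}(m)|\lesssim\tau,\qquad
|\nabla_\kappa R_{\alpha\beta}(m)|\lesssim\tau^{3/2}W_\kappa .
\end{equation}
\end{lemma}

\begin{proof}
On $\cO$ we have $\sum_j|v_j|^2\le d+3$. By \eqref{eq:AS}, all products of
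consecutive matrices $A_j$ are bounded. This gives the first two bounds.

Next, $|X_\kappa u_j|\lesssim\sqrt\tau\,W_\kappa$, and \eqref{eq:frame} gives
$|X_\kappa v_j|\le\sqrt\tau(\one_{j=[\kappa]}+W_\kappa|v_j|)$. Since $A-I$ and
$S-I$ vanish to second order at $v=0$,
$$|X_\kappa A_j|+|X_\kappa S_j|\lesssim
\sqrt\tau\,\big(\one_{j=[\kappa]}+W_\kappa|v_j|^2\big).$$
Differentiating \eqref{eq:prod} gives
$|X_\kappa(\theta_m(X_\alpha))|\lesssim\tau W_\kappa$. Hence
$|X_\kappa R_{\alpha\beta}(m)|\lesssim\tau^{3/2}W_\kappa$. The connection
terms in $\nabla_\kappa R$ obey the same bound, because the connection acts
within blocks of size $d$.
\end{proof}

\begin{lemma}\label{lem:W}
For every vector field $U$ we have
$\|\one_{\cO}WU\|_2\lesssim\|U\|_{1,2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:omega}, on $\cO$ the matrix $\tau^{-1/2}\omega_m(X_\alpha)$
differs by a bounded amount from
$$\sum_{j\le m}\one_{\{\sum_{i<j}|v_i|^2\le d+3\}}
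\Rm_{u_{j-1}}\big(b_j,\theta_{j-1}(X_\alpha)\big).$$
This is a martingale with conditionally Gaussian increments of variance
$O(\tau)$, so its maximum has uniform Gaussian tails. As $W^2/d$ is an average
of the $W_\alpha^2$, Jensen's inequality gives
$\E\exp(c\one_{\cO}W^2)\lesssim1$ for some $c>0$.

We also have $\operatorname{Ent}(f^2)\le2\|Df\|_2^2$, by the martingale
argument of \cite{CHL}. To see this, let $f\in C_c^\infty$, let $\E_j$ be the
conditional expectation given $b_1,\dots,b_j$, and put $h_j:=\E_jf^2$. The
rotations in \eqref{eq:frame} integrate to zero, so
$\partial_\alpha h_j=2\E_j(fX_\alpha f)$ when $[\alpha]=j$. The Gaussian
logarithmic Sobolev inequality in $b_j$ and the Cauchy--Schwarz inequality
give
$$\E[h_j\log h_j-h_{j-1}\log h_{j-1}]\le2\sum_{[\alpha]=j}\|X_\alpha f\|_2^2,$$
and we sum over $j$.

The entropy inequality now yields
$$c\,\E[\one_{\cO}W^2f^2]\le\operatorname{Ent}(f^2)
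+\|f\|_2^2\log\E\exp(c\one_{\cO}W^2)\lesssim\|f\|_{1,2}^2 .$$
By density we may take $f=|U|$, for which $|Df|\le|\nabla U|$.
\end{proof}

\section{The operator $\uL_n$}\label{sec:uL}

The torsion in \eqref{eq:ricci} is not bounded uniformly in $n$, since
$|b|\approx\sqrt N$. We first turn it into a divergence. Define $Q$, by
recursion on the blocks, through
\begin{equation}\label{eq:Q}
Q_{\alpha\beta}=R_{\alpha\beta}+\tfrac12Q_{\alpha\beta}^{\gamma\iota}R_{\gamma\iota}.
\end{equation}
The $m$-th block of the last term involves only indices with
$[\gamma]=[\iota]<m$. So $Q$ is well defined and adapted. By Lemma \ref{lem:R}
and the discrete Gronwall inequality, applied to \eqref{eq:Q} and then to its
covariant derivative, $Q$ satisfies the bounds \eqref{eq:Rbound} on $\cO$. A
related damping of the curvature operator occurs in \cite{EL}.

\begin{lemma}\label{lem:comm}
For every smooth tensor $s$,
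$$\nabla_\alpha\nabla_\beta s-\nabla_\beta\nabla_\alpha s
=Q_{\alpha\beta}\cdot s
+\nabla_\gamma^*\big(Q_{\alpha\beta}^{\gamma\iota}\nabla_\iota s\big).$$
\end{lemma}

\begin{proof}
Suppress $\alpha$ and $\beta$. Skew symmetry, \eqref{eq:ricci} and
\eqref{eq:Q} give
$$Q^{\gamma\iota}\nabla_\gamma\nabla_\iota s=(Q-R)\cdot s-\nabla_{(Q-R)b}\,s.$$
By \eqref{eq:adapted}, therefore,
$$\nabla_\gamma^*(Q^{\gamma\iota}\nabla_\iota s)
=-\nabla_{Qb}\,s-Q^{\gamma\iota}\nabla_\gamma\nabla_\iota s
=-\nabla_{Rb}\,s-(Q-R)\cdot s .$$
Substitute this into \eqref{eq:ricci}.
\end{proof}

For a $2$-tensor $Y$ let $Y^{\sf T}$ be its transpose, and put
$(\cQ Y)_{\gamma\beta}:=Q_{\alpha\beta}^{\gamma\iota}Y_{\alpha\iota}$. Our
convention is $(\nabla U)_{\gamma\beta}=\nabla_\gamma U_\beta$. The estimate
in the next proposition is a discrete counterpart of one by Cruzeiro and Fang
\cite{CF}.

\begin{proposition}\label{prop:div}
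For smooth compactly supported vector fields $U$ and $V$,
\begin{equation}\label{eq:energy}
\E[\delta U\,\delta V]
=\E\big[\ip{U,V}+\ip{(I+\cQ)(\nabla U)^{\sf T},\nabla V}\big].
\end{equation}
Moreover, $\|\delta Y\|_2\lesssim\|Y\|_{1,2}$ for tensors $Y$ of order one,
two or three supported in $\cO$.
\end{proposition}

\begin{proof}
Let $U$ and $V$ be tensors of the same order, of which we display only the
first index. Since $\nabla b=I$,
$$\nabla_\beta\delta U=U_\beta+\nabla_\alpha^*\nabla_\beta U_\alpha
+(\nabla_\alpha\nabla_\beta-\nabla_\beta\nabla_\alpha)U_\alpha .$$
Apply Lemma \ref{lem:comm}, pair with $V$ and integrate by parts:
\begin{align*}
\E\ip{\delta U,\delta V}=\E\big[&\ip{U,V}
+\ip{\nabla_\beta U_\alpha,\nabla_\alpha V_\beta}\\
&+Q_{\alpha\beta}^{\gamma\iota}\ip{\nabla_\iota U_\alpha,\nabla_\gamma V_\beta}
+\ip{Q_{\alpha\beta}\cdot U_\alpha,V_\beta}\big].
\end{align*}
By \eqref{eq:adapted}, in the last term $Q_{\alpha\beta}$ acts only on the
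indices not displayed. For vector fields this term is absent, and we get
\eqref{eq:energy}. On $\cO$ each $Q_{\alpha\beta}$ has operator norm
$O(\tau)$. Since $\tau N=d$, the Cauchy--Schwarz inequality in $\alpha$ and
$\beta$ bounds the last two terms by $C|\nabla U||\nabla V|+C|U||V|$.
\end{proof}

For a vector field $U$ define the $2$-tensors
$$(ZU)_{\gamma\beta}:=\nabla_\kappa^*\big(Q_{\beta\gamma}^{\kappa\nu}U_\nu\big),
\qquad KU:=\cQ\nabla U+(I+\cQ)ZU .$$
If $U=DF$ is a gradient, Lemma \ref{lem:comm} gives
$(\nabla U)^{\sf T}=\nabla U+ZU$. In this case \eqref{eq:energy} becomes
\begin{equation}\label{eq:weitz}
\E[LF\,\delta V]=\E\big[\ip{DF,V}+\ip{\nabla DF+KDF,\nabla V}\big].
\end{equation}
The advantage of \eqref{eq:weitz} is that $(KU)_{\gamma\beta}$ involves only
the components $U_\nu$ with $[\nu]>[\beta]$.

For $\lambda\ge1$ put $g_\beta:=e^{\lambda\tau[\beta]}$. Let $G$ multiply each
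component of a tensor by $g_\beta$, where $\beta$ is its last index. Then $G$
commutes with $\nabla$. Fix smooth functions
$\chi_0,\psi_0:[0,\infty)\to[0,1]$ such that
\begin{align*}
\chi_0&=1\text{ on }[0,d+1],&\operatorname{supp}\chi_0&\subseteq[0,d+2),\\
\psi_0&=1\text{ on }[0,d+2],&\operatorname{supp}\psi_0&\subseteq[0,d+3).
\end{align*}
Put $\chi:=\chi_0(\tau|b|^2)$ and $\psi:=\psi_0(\tau|b|^2)$. From $D|b|^2=2b$
and $L|b|^2=2|b|^2-2N$ we obtain
\begin{equation}\label{eq:cutoff}
|D\chi|+|D\psi|\lesssim\sqrt\tau,\qquad |L\chi|\lesssim1 .
\end{equation}
Finally, let $\widetilde KU:=GK(\psi G^{-1}U)$. This is a first order
differential operator with smooth compactly supported coefficients.

\begin{proposition}\label{prop:small}
There is a constant $C$, depending only on $M$, such that with
$\eps:=C\lambda^{-1/2}$ we have
\begin{equation}\label{eq:small}
\|\widetilde KU\|_2\le\eps\|U\|_{1,2},\qquad
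|\widetilde K(hU)-h\widetilde KU|\le\eps|Dh||U|
\end{equation}
for all vector fields $U$ and functions $h$.
\end{proposition}

\begin{proof}
In this proof the constants are also independent of $\lambda$. Summing a
geometric series gives
\begin{equation}\label{eq:geom}
\tau\sum_{[\beta]<m}g_\beta^2\le\frac d{2\lambda}\,e^{2\lambda\tau m}.
\end{equation}
Since $Q$ is adapted and its entries are $O(\tau)$, on $\cO$ we have
\begin{equation}\label{eq:GQ}
|G\cQ Y|^2\lesssim\sum_m\sum_{[\beta]<m}g_\beta^2\,\tau^2N
\sum_\alpha\sum_{[\iota]=m}|Y_{\alpha\iota}|^2\lesssim\lambda^{-1}|GY|^2
\end{equation}
for every $2$-tensor $Y$.

Let $U$ be supported in $\cO$. Then $GZU=\delta Y$ for the $3$-tensor
$Y_{\kappa\gamma\beta}:=g_\beta Q_{\beta\gamma}^{\kappa\nu}U_\nu$. By
\eqref{eq:geom} and the bounds \eqref{eq:Rbound} for $Q$,
$$|Y|^2\lesssim\lambda^{-1}|GU|^2,\qquad
|\nabla Y|^2\lesssim\lambda^{-1}\big(|\nabla GU|^2+W^2|GU|^2\big).$$
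Proposition \ref{prop:div} and Lemma \ref{lem:W} give
$\|GZU\|_2\lesssim\lambda^{-1/2}\|GU\|_{1,2}$. Moreover,
$$|GZ(hU)-hGZU|\le|Dh||Y|\lesssim\lambda^{-1/2}|Dh||GU|.$$
By \eqref{eq:GQ}, both estimates remain true with $K$ in place of $Z$. Now
replace $U$ by $\psi G^{-1}U$ and use \eqref{eq:cutoff}.
\end{proof}

Let $\cV$ be the space of vector fields with $\|U\|_{1,2}<\infty$. We always
take $\lambda$ so large that $\eps\le\frac12$.

\begin{definition}
The operator $\uL=\uL_n$ is the sectorial operator on $L^2(\mu_n;\R^N)$
associated with the bounded coercive form
$$\ul(U,V):=\E\big[\ip{U,V}+\ip{\nabla U+\widetilde KU,\nabla V}\big],
\qquad U,V\in\cV.$$
\end{definition}

Let $F$ be smooth with $\operatorname{supp}F\subseteq\operatorname{supp}\chi$.
Applying \eqref{eq:weitz} to $\psi GV$ and using density, we get
\begin{equation}\label{eq:intertwine}
\ul(GDF,V)=\E[LF\,\delta(\psi GV)],\qquad V\in\cV.
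\end{equation}
In other words, $\uL\,GDF=GD\,LF$.

\section{Intermezzo: a Bellman function}\label{sec:bellman}

We use a smooth variant of the function of Nazarov and Treil \cite{NT}. Let
$p>2$ and $\eta>0$. For $s\in\R$ and $z\in\R^N$ put
$$y:=(|z|^2+\eta^2)^{1/2},\qquad \varrho:=(|s|^{2p-2}+y^2)^{1/2},\qquad
\Psi(s,z):=c_py^q+s^2\varrho^{2-q}.$$

\begin{lemma}\label{lem:bellman}
If $c_p$ is large enough, the $C^2$-function $\Psi$ has the following
properties, with constants depending only on $p$:
\begin{enumerate}
\item $0\le\Psi\lesssim|s|^p+y^q$ and $s\Psi_s\ge y^{2-q}s^2$;
\item $\operatorname{Hess}\Psi(\sigma,\zeta)\ge y^{2-q}\sigma^2+y^{q-2}|\zeta|^2$
for all $(\sigma,\zeta)\in\R\times\R^N$;
\item $\Psi_{ss}\lesssim\varrho^{2-q}$, $|\Psi_{sz}|\lesssim1$ and
$\|\Psi_{zz}\|\lesssim y^{q-2}$;
\item $\Psi_z=az$, where $y^{q-2}\le a\lesssim y^{q-2}$,
$|z||a_s|\lesssim1$ and $|z||a_z|\lesssim y^{q-2}$.
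\end{enumerate}
\end{lemma}

\begin{proof}
Put $r:=|s|^{2p-2}\varrho^{-2}\in[0,1]$. Differentiation gives
\begin{gather*}
\Psi_s=s\varrho^{2-q}\big(2+(p-2)r\big),\qquad
\Psi_{ss}=\varrho^{2-q}\big(2+(p-2)r(2p+1-pr)\big),\\
a=c_pq\,y^{q-2}+(2-q)s^2\varrho^{-q}.
\end{gather*}
Since $|s|\le\varrho^{q-1}$, we have $|s|\varrho^{1-q}\le1$ and
$s^2\varrho^{-q}\le y^{q-2}$. This proves (1), (3) and (4). It also shows that
the Hessian of $s^2\varrho^{2-q}$ is at least
$$2y^{2-q}\sigma^2-C|\sigma||\zeta|-Cy^{q-2}|\zeta|^2,$$
with $C$ independent of $c_p$. The Hessian of $y^q$ is at least
$q(q-1)y^{q-2}|\zeta|^2$, so (2) holds for large $c_p$.
\end{proof}

\section{The Riesz transform of $L_n$}\label{sec:riesz}

Put $\Lambda:=I+L$ and $\uLa:=I+\uL$. For a bounded function $f$ and
$V\in L^2(\mu_n;\R^N)$ write
$$f_t:=e^{-t\sqrt\Lambda}f,\qquad V_t:=e^{-t\sqrt{\uLa^*}}V .$$
Primes denote derivatives in $t$. By subordination, $t\mapsto f_t$ is smooth
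from $(0,\infty)$ to $L^\infty$, and $\|f_t\|_p\le e^{-t}\|f\|_p$. By elliptic
regularity, $f_t$ and its $t$-derivatives are smooth functions on $\R^N$. The
map $t\mapsto V_t$ is smooth from $(0,\infty)$ to $\Dom_2(\uLa^*)\subseteq\cV$,
and it decays exponentially together with its derivatives.

\begin{proposition}\label{prop:bilinear}
Let $2<p<\infty$. If $\lambda$ is large enough, depending only on $p$ and $M$,
then $\|V_t\|_q\le\|V\|_q$ and
$$\int_0^\infty\E\Big[\big(|f_t|+|Df_t|\big)
\big(|V_t'|+|\delta(\psi GV_t)|\big)\Big]\,t\,dt\lesssim\|f\|_p\|V\|_q .$$
\end{proposition}

\begin{proof}
We evaluate $\Psi$, $y$ and $a$ at $(f_t,V_t)$. Put $m(t):=\E\Psi$ and
$$\cD(t):=\E\big[y^{2-q}(f_t^2+|Df_t|^2)
+y^{q-2}(|V_t|^2+|\nabla V_t|^2+|V_t'|^2)\big].$$

\emph{Step 1.} By Lemma \ref{lem:bellman}(3) and $y\ge\eta$, we may
differentiate twice under the expectation, and $aV_t\in\cV$. Since
$f_t''=\Lambda f_t$ and $V_t''=\uLa^*V_t$,
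$$m''=\E\big[\operatorname{Hess}\Psi(f_t',V_t')+\Psi_s\Lambda f_t
+a|V_t|^2\big]+\ul(aV_t,V_t).$$
We integrate the term $\E[\Psi_sLf_t]$ by parts. To justify this, insert
radial cut-offs increasing to $1$ whose gradients tend uniformly to $0$. We
have $\Psi_s\in L^2$, the coefficient $\Psi_{sz}$ is bounded, and monotone
convergence applies to $\Psi_{ss}|Df_t|^2$. This also shows that
$\cD(t)<\infty$. As $\Psi$ is radial in $z$ and $\nabla$ is metric, the chain
rule gives
\begin{align*}
m''=\E\Big[&\operatorname{Hess}\Psi(f_t',V_t')
+\sum_\alpha\operatorname{Hess}\Psi(X_\alpha f_t,\nabla_\alpha V_t)\\
&+f_t\Psi_s+2a|V_t|^2+\ip{\widetilde K(aV_t),\nabla V_t}\Big].
\end{align*}
By Lemma \ref{lem:bellman}, it follows that
$m''\ge\cD+\E\ip{\widetilde K(aV_t),\nabla V_t}$.

\emph{Step 2.} Lemma \ref{lem:bellman}(4) gives
$|V_t|^2|D\sqrt a|^2\lesssim y^{2-q}|Df_t|^2+y^{q-2}|\nabla V_t|^2$. Hence
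\begin{equation}\label{eq:sqrta}
\|\sqrt a\,\nabla V_t\|_2^2+\big\||V_t||D\sqrt a|\big\|_2^2
+\|\sqrt a\,V_t\|_{1,2}^2\lesssim\cD,
\end{equation}
with a constant depending only on $p$. Apply \eqref{eq:small} with $h=\sqrt a$
and $U=\sqrt a\,V_t$. This yields
$$\big|\E\ip{\widetilde K(aV_t),\nabla V_t}\big|
\le\eps\Big(\|\sqrt a\,V_t\|_{1,2}+\big\||V_t||D\sqrt a|\big\|_2\Big)
\|\sqrt a\,\nabla V_t\|_2\le C_p\,\eps\cD .$$
Fix $\lambda$ so that $C_p\,\eps\le\frac12$. Then $m''\ge\frac12\cD$.

\emph{Step 3.} The function $m$ is nonnegative, bounded and convex on
$(0,\infty)$. So it is nonincreasing, and
$$\int_0^\infty\cD(t)\,t\,dt\le2m(0+)\lesssim\|f\|_p^p+\|V\|_q^q+\eta^q .$$
Taking $f=0$ and letting $\eta\downarrow0$ in $m(t)\le m(0+)$ gives
$\|V_t\|_q\le\|V\|_q$. Next,
$$\sqrt a\,\delta(\psi GV_t)=\delta(\psi G\sqrt a\,V_t)+\ip{D\sqrt a,\psi GV_t}.$$
Proposition \ref{prop:div} and \eqref{eq:sqrta} therefore give
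$\|\sqrt a\,\delta(\psi GV_t)\|_2^2\lesssim\cD$. By the Cauchy--Schwarz
inequality, the expectation in the statement is at most $C\cD(t)$. Let
$\eta\downarrow0$, and use homogeneity in $f$ and in $V$.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $2<p<\infty$. For all bounded $f$, uniformly in $n$,
$$\|D(\chi\Lambda^{-1/2}f)\|_p\lesssim\|f\|_p .$$
\end{theorem}

\begin{proof}
Let $F:=\Lambda^{-1/2}f$. This function is bounded, $\|F\|_p\le\|f\|_p$, and
$F_t'=-f_t$. Put $U_t:=GD(\chi F_t)$. Let $V\in L^2(\mu_n;\R^N)$, and denote
the inner product of this space by $(\cdot,\cdot)$. Applying
\eqref{eq:intertwine} to $\chi F_t$ and to $\chi F_t'$, we obtain
$$(U_t,V_t'')=(U_t'',V_t)+e_0(t),\qquad (U_t',V_t'')=(U_t''',V_t)+e_1(t),$$
where
$$e_0(t):=\E\big[([L,\chi]F_t)\,\delta(\psi GV_t)\big],\qquad
e_1(t):=\E\big[([L,\chi]F_t')\,\delta(\psi GV_t)\big].$$
The second identity says that $(U_t'',V_t)-(U_t',V_t')$ has derivative
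$-e_1(t)$. This difference vanishes at infinity, so
$$\frac{d^2}{dt^2}(U_t,V_t)=4(U_t',V_t')+e_0(t)+2\int_t^\infty e_1(s)\,ds .$$
Both $U_t$ and $V_t$ are continuous in $L^2$ at $t=0$. Integrating twice gives
$$|(U_0,V)|\le\int_0^\infty\big(4|(U_t',V_t')|+|e_0(t)|\big)\,t\,dt
+\int_0^\infty|e_1(t)|\,t^2\,dt .$$
By \eqref{eq:cutoff}, we have $|D(\chi w)|+|[L,\chi]w|\lesssim|w|+|Dw|$ for
every function $w$. Proposition \ref{prop:bilinear}, applied to $f$ and to
$F$, bounds the first integral by $C\|f\|_p\|V\|_q$. Applied to $f_s$ and
$V_s$, it bounds the second:
$$2\int_0^\infty\!\!\int_0^\infty|e_1(s+t)|\,t\,dt\,ds
\lesssim\int_0^\infty\|f_s\|_p\|V_s\|_q\,ds\le\|f\|_p\|V\|_q .$$
Thus $\|GD(\chi F)\|_p\lesssim\|f\|_p$. Since $g_\beta\ge1$, the theorem
follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We restore the subscript $n$ on $D_n$, $L_n$, $\Lambda_n$ and $\chi_n$. The
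symbols $D$, $L$ and $\Lambda=I+L$ again refer to path space. Let $n$ run
through the powers of $2$. We regard $L^p(\mu_n)$ as a subspace of $L^p(\mu)$
by setting
\begin{equation}\label{eq:coupling}
b_j=\tau^{-1/2}\big(B(j\tau)-B((j-1)\tau)\big).
\end{equation}
We also embed $\R^N$ isometrically in $H$, sending $z$ to the step function
equal to $\tau^{-1/2}z_j$ on $((j-1)\tau,j\tau]$.

Let $\mathscr C$ be the space of smooth cylindrical functions
$\Phi=\varphi(x(t_1),\dots,x(t_k))$ with dyadic times $t_i$. By continuity of
the paths it is dense in $\Sob^{1,p}$. For such $\Phi$ and large $n$, put
$\Phi_n:=\chi_n\,\varphi(x_{nt_1},\dots,x_{nt_k})$.

\begin{lemma}\label{lem:approx}
The sequences $\Phi_n$ and $D_n\Phi_n$ are uniformly bounded and converge in
probability to $\Phi$ and $D\Phi$.
\end{lemma}

\begin{proof}
Boundedness follows from Lemma \ref{lem:R}. We have $\chi_n\to1$ in
probability and $D_n\chi_n\to0$ uniformly. The frames $u_j$ solve the
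horizontal equation driven by the polygonal interpolation of $B$. By the
Wong--Zakai theorem, $\max_j\operatorname{dist}(u_j,u(j\tau))\to0$ in
probability; see \cite{AD}.

By \eqref{eq:AS},
$A_j-I=-\frac\tau2\Ric_{u_{j-1}}+\tau\Delta_j+O(|v_j|^3)$ on $\cO$, where the
$\Delta_j$ are martingale differences with bounded variance. Doob's inequality
shows that
$$\max_m\Big|\sum_{j\le m}(A_j-I)+\frac12\int_0^{m\tau}\Ric_{u(t)}\,dt\Big|\to0$$
in probability. Also $\sum_j|A_j-I|\lesssim1$ on $\cO$, and $\max_j|v_j|\to0$
in probability. Summation by parts and Gronwall's inequality now give
$$\max_{i\le m}|A_m\cdots A_{i+1}S_i-T_{m\tau,i\tau}|\to0$$
in probability. The claim follows from \eqref{eq:prod}.
\end{proof}

The next lemma shows that limits belong to the closure of the cylindrical
functions. This is stronger than having a weak gradient.

\begin{lemma}\label{lem:closure}
Let $F_n$ be locally Sobolev functions on $\R^N$ such that
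$$\sup_n\big(\|F_n\|_\infty+\|D_nF_n\|_r\big)<\infty
\quad\text{for all }r<\infty .$$
Suppose that $F_n\to F$ weakly in $L^2(\mu)$ along a subsequence. Then, for all
$1<p<\infty$, we have $F\in\Sob^{1,p}$, and $D_nF_n\to DF$ weakly in
$L^p(\mu;H)$ along that subsequence.
\end{lemma}

\begin{proof}
\emph{Step 1.} We turn $F_n$ into a cylindrical function. Let
$\zeta_n:=\zeta_0(\tau\sum_j|b_j|^4)$, where $\zeta_0$ is a smooth compactly
supported cut-off equal to $1$ on $[0,d(d+2)+1]$. Then $\zeta_n\to1$ in
probability and $|D_n\zeta_n|\lesssim1$. On the support of $\zeta_n$ we have
$\max_j|v_j|\lesssim\tau^{1/4}$. For large $n$, the map
$b\mapsto(x_1,\dots,x_n)$ is therefore a diffeomorphism from a neighbourhood
of this support onto an open subset of $M^n$.

Transport $\zeta_nF_n$ to $M^n$ by this map, extend it by zero, and evaluate
it at $(x(\tau),x(2\tau),\dots,x(1))$. Call the result $\widetilde F_n$.
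Smooth approximation on $M^n$ shows that $\widetilde F_n\in\Sob^{1,p}$. In
Steps 2 and 3, a path is assigned the point $b$ for which $x_j=x(j\tau)$,
instead of the point \eqref{eq:coupling}.

\emph{Step 2.} We show that $\widetilde F_n\to F$ weakly. Let $p_\tau$ be the
heat kernel, and let $\mathsf J_j$ be the Jacobian of the exponential map at
$u_{j-1}v_j$. On the support of $\zeta_n$, the law of $b$ has density
$$\rho_n=\prod_j(2\pi\tau)^{d/2}e^{|b_j|^2/2}\,p_\tau(x_{j-1},x_j)\,\mathsf J_j$$
with respect to $\mu_n$. Uniformly for $v_j$ in a small ball, the heat kernel
expansion \cite[Chapter 5]{Hs} gives
$$(2\pi\tau)^{d/2}e^{|b_j|^2/2}p_\tau(x_{j-1},x_j)
=\mathsf J_j^{-1/2}+\tfrac\tau{12}\operatorname{tr}\Ric_{u_{j-1}}
+O(\tau|v_j|+\tau^2).$$
Moreover $\mathsf J_j=1-\frac16\ip{\Ric_{u_{j-1}}v_j,v_j}+O(|v_j|^3)$. Hence,
on the support of $\zeta_n$,
$$\log\rho_n=\frac\tau{12}\sum_j\big(\operatorname{tr}\Ric_{u_{j-1}}
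-\ip{\Ric_{u_{j-1}}b_j,b_j}\big)+O(\sqrt\tau).$$
The right-hand side is uniformly bounded there. Under $\mu_n$ its first term
is a martingale sum of variance $O(\tau)$. So $\rho_n\zeta_n$ is bounded and
tends to $1$ in $\mu_n$-probability. For $\Phi\in\mathscr C$, Lemma
\ref{lem:approx} now gives
$$\E[\widetilde F_n\Phi]=\int\rho_n\zeta_nF_n\Phi_n\,d\mu_n+o(1)\to\E[F\Phi].$$

\emph{Step 3.} We show that $\widetilde F_n$ is bounded in $\Sob^{1,p}$. Let
$h\in H$, define $\xi$ by \eqref{eq:xi}, and put $O_j:=u_j^{-1}u(j\tau)$. Then
$\ip{D\widetilde F_n,h}=X(\zeta_nF_n)$, where $X$ is the tangent vector at $b$
with $\theta_j(X)=O_j\xi(j\tau)$ for all $j$. By \eqref{eq:theta} and
\eqref{eq:AS},
$$\sqrt\tau\,|k_j(X)|\lesssim|\xi(j\tau)-\xi((j-1)\tau)|
+\big(|O_j-O_{j-1}|+|v_j|^2\big)\|\xi\|_\infty .$$
We have $\|\xi\|_\infty+|\xi'|_H\lesssim|h|_H$, and
$n\sum_j|v_j|^4\lesssim1$ on the support of $\zeta_n$. Thus
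\begin{equation}\label{eq:distort}
|D\widetilde F_n|^2\lesssim\Big(1+n\sum_j|O_j-O_{j-1}|^2\Big)\,
|D_n(\zeta_nF_n)(b)|^2 .
\end{equation}

Choose a smooth matrix function $\Xi$ on $O(M)^2$ such that
$\Xi(u,u')=I-u'^{-1}\Pi u$ when the base points are close, where $\Pi$ is
parallel transport along the short geodesic between them. On the support of
$\zeta_n$,
$$|O_j-O_{j-1}|=\big|\Xi\big(u((j-1)\tau),u(j\tau)\big)\big|.$$
Both $\Xi$ and its first horizontal derivatives in $u'$ vanish on the
diagonal. By It\^o's formula and the Burkholder--Davis--Gundy inequality, the
right-hand side is $O(\tau)$ in every $L^r(\mu)$. The first factor in
\eqref{eq:distort} is therefore bounded in every $L^r(\mu)$. So is the second,
by the hypothesis and the bound on $\rho_n$. H\"older's inequality shows that
$\widetilde F_n$ is bounded in the reflexive space $\Sob^{1,p}$. By Step 2,
$F\in\Sob^{1,p}$.

\emph{Step 4.} We return to \eqref{eq:coupling}. Let $\Phi\in\mathscr C$ and
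let $h$ be a dyadic step function. For large $n$ we have $h\in\R^N$ and
$\ip{h,b}=\int_0^1\ip{h,dB}$. Since the adjoint of $X_\alpha$ is
$b_\alpha-X_\alpha$,
$$\E[\Phi_n\ip{D_nF_n,h}]
=\E\Big[F_n\Big(\Phi_n\int_0^1\ip{h,dB}-\ip{D_n\Phi_n,h}\Big)\Big].$$
By Lemma \ref{lem:approx}, and by \eqref{eq:ibp} applied to $F\Phi$, the
right-hand side tends to $\E[\Phi\ip{DF,h}]$. The fields $\Phi h$ span a dense
subspace of $L^q(\mu;H)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: resolvents.} Let $f\in L^\infty(\mu)$, and let $f_n$ be its
conditional expectation given the vector \eqref{eq:coupling}. Then $f_n\to f$
in $L^2(\mu)$. Fix $s\ge0$ and put $F_n:=(s+\Lambda_n)^{-1}f_n$. The functions
$F_n$ and $\Lambda_n^{1/2}F_n=\Lambda_n^{-1/2}(f_n-sF_n)$ are bounded by
$2\|f\|_\infty$. By Theorem \ref{thm:finite}, Lemma \ref{lem:closure} applies
to $\chi_nF_n$.

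Let $F$ be a weak limit of $F_n$ along a subsequence. It is also the weak
limit of $\chi_nF_n$. Hence $F\in\Sob^{1,2}$ and $D_n(\chi_nF_n)\to DF$ weakly.
Since $D_nF_n$ is bounded in $L^2$, the difference $D_nF_n-D_n(\chi_nF_n)$
tends to $0$ in $L^1$. For $\Phi\in\mathscr C$, Lemma \ref{lem:approx} lets us
pass to the limit in
$$(s+1)\E[F_n\Phi_n]+\E\ip{D_nF_n,D_n\Phi_n}=\E[f_n\Phi_n].$$
As $\mathscr C$ is dense in $\Sob^{1,2}$, we find that $F=(s+\Lambda)^{-1}f$.
So the whole sequence converges weakly to this limit. The formula
$\Lambda^{-1/2}=\pi^{-1}\int_0^\infty(s+\Lambda)^{-1}s^{-1/2}\,ds$ then shows
that $\Lambda_n^{-1/2}f_n\to\Lambda^{-1/2}f$ weakly.

\emph{Step 2: the upper estimate.} Let $p>2$. Apply Theorem \ref{thm:finite}
and Lemma \ref{lem:closure} to $\chi_n\Lambda_n^{-1/2}f_n$. We obtain
\begin{equation}\label{eq:upper}
\Lambda^{-1/2}f\in\Sob^{1,p},\qquad\|D\Lambda^{-1/2}f\|_p\lesssim\|f\|_p .
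\end{equation}

For $1<p\le2$ we use \cite[Theorem 5.1]{CJLL}. It concerns a closed densely
defined operator $D$ from $L^2$ to a space of square integrable sections. If
$e^{-tD^*D}$ is sub-Markovian, and $DF=0$ almost everywhere on $\{F=0\}$ for
all $F$ in the domain, then $D(D^*D)^{-1/2}$ is bounded in $L^p$ for
$1<p\le2$. In our case the locality condition is a standard consequence of the
chain rule \cite[Chapter I]{BH}. Since $\Sob^{1,2}\subseteq\Sob^{1,p}$,
\eqref{eq:upper} holds in this range too.

By closedness, \eqref{eq:upper} extends to all $f\in L^p(\mu)$, for every
$1<p<\infty$. Thus $\Dom_p(\sqrt L)\subseteq\Sob^{1,p}$ and
$\|DF\|_p\lesssim\|F\|_p+\|\sqrt LF\|_p$. Replacing $F$ by $F-\E F$ and using
the spectral gap \cite{Fa}, we get $\|DF\|_p\lesssim\|\sqrt LF\|_p$.

\emph{Step 3: the lower estimate.} Let $F\in\mathscr C$ and
$f\in L^\infty(\mu)$. By Step 2 in $L^q$,
$$|\E[f\sqrt LF]|=|\E\ip{DF,DL^{-1/2}(f-\E f)}|\lesssim\|DF\|_p\|f\|_q .$$
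Hence $F\in\Dom_p(\sqrt L)$ and $\|\sqrt LF\|_p\lesssim\|DF\|_p$. Since
$\mathscr C$ is dense in $\Sob^{1,p}$ and $\sqrt L$ is closed, the same holds
for all $F\in\Sob^{1,p}$.
\end{proof}

\end{document}
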